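\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Td}{\tilde{\mathbf T}^d}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
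\newcommand{\cV}{\mathcal{V}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\RN}{\mathsf{R}_N}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\lgap}{\lambda_{\rm gap}}
\newcommand{\llin}{\lambda_{\rm lin}}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title{On cutoff for multi-dimensional hypocoercive Kac gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We determine how long a spatially inhomogeneous gas of $N$ particles takes to reach equilibrium, measured in total variation on its full phase space. The particles stream freely on a torus and undergo random binary collisions that conserve momentum and energy. They start independently, from a law that may be arbitrarily far from a Maxwellian. We prove that the distance to equilibrium equals $\erf\big(\frac12\sqrt{NH(t)}\big)+o(1)$, where $H(t)$ is Boltzmann's $H$-function for the limiting kinetic equation. This holds uniformly for $t\ge\log N$, and for generic data uniformly for $t\ge0$. Consequently the gas has a cutoff in the sense of Aldous and Diaconis, with a bounded window. Generically the cutoff occurs at time $(1+o(1))\log N/(2\lambda)$, where $\lambda$ is the hypocoercive spectral gap of the linearized equation. The proof constructs the $N$-particle law up to a small error in total variation. Far from equilibrium it uses gases of collision clusters that are repeatedly dissolved. Near equilibrium it uses a correlation hierarchy with a moving truncation.

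\medskip\noindent
\textbf{keywords:} kinetic equations, Kac's master equation, hypocoercivity, cutoff phenomenon, cluster expansions

\section{Introduction}

We consider $N$ particles on the torus $\Td$ of side length $L$, in dimension $d\ge2$. The normalized Lebesgue measure on $\Td$ is denoted by $\mathrm{d}\tilde x$. Particle $i$ has the state $z_i=(x_i,v_i)\in Z:=\Td\times\R^d$ and moves with velocity $v_i$. Each pair $\{i,j\}$ collides at rate $\beta(x_i-x_j)/N$. Here $\beta\ge0$ is continuous and even, $\beta(0)>0$ and $\int\beta\dd\tilde x=1$; its support may be arbitrarily small. A collision replaces the velocities $v,v_*$ by
\[
 v'=\frac{v+v_*}2+\frac{|v-v_*|}2\,\sigma\ ,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\,\sigma\ ,
\]
where $\sigma$ has the uniform law $\mathrm{d}\sigma$ on the unit sphere. This is the spatially inhomogeneous version of Kac's model \cite{Kac} for Maxwellian molecules.

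Let $M_1(v):=(2\pi)^{-d/2}e^{-|v|^2/2}$ and $\mu:=M_1(v)\dd\tilde x\dd v$. Let $\PP_{ij}$ average a function over the outcomes of a collision of $i$ and $j$. The density $F_N(t)$ of the gas with respect to $\mu^N$ solves the master equation
\begin{equation}\label{master}
 \partial_tF_N+\sum_iv_i\cdot\nabla_{x_i}F_N=\frac1N\sum_{i<j}\beta(x_i-x_j)(\PP_{ij}F_N-F_N)\ ,\qquad F_N(0)=(f^I/M_1)^{\otimes N}\ .
\end{equation}
As $N\to\infty$ with $t$ fixed, the law of one particle converges \cite{GM} to the solution of the Boltzmann equation with delocalized collisions \cite{Mo},
\begin{equation}\label{boltz}
 \partial_tf+v\cdot\nabla_xf=\int\beta(x-x_*)\big[f(x,v')f(x_*,v_*')-f(x,v)f(x_*,v_*)\big]\dd\sigma\dd v_*\dd\tilde x_*\ ,\qquad f(0)=f^I\ .
\end{equation}
We call $f^I$ \emph{admissible} if it is lower semicontinuous and positive a.e., if $f^I\le Ce^{-\alpha|v|^2}$ for some $C,\alpha>0$, and if
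\[
 \int_Z(1,v,|v|^2)\,f^I\dd\tilde x\dd v=(1,0,d)\ .
\]
No smallness is required. An example is a gas released from a small container into an ambient gas of arbitrarily low density.

Let $F_N^{\rm eq}$ be the conditional expectation of $F_N(0)$, under $\mu^N$, given the total momentum and energy. This is the mixture of microcanonical ensembles selected by the initial law. If $f^I=\varrho^I(x)M_1(v)$, it is the Gibbs state $F_N^{\rm eq}=1$. We shall compare the two non-increasing functions
\[
 d_N(t):=\tfrac12\|F_N(t)-F_N^{\rm eq}\|_{L^1(\mu^N)}\qquad\text{and}\qquad H(t):=\int_Zf(t)\log\frac{f(t)}{M_1}\dd\tilde x\dd v\ .
\]

Achleitner, Arnold and Carlen \cite{AAC} proved explicit hypocoercive decay rates for linearized BGK models that conserve mass, momentum and energy. They observed that their $L^1$ bound has a long plateau followed by exponential decay, and compared this with the cutoff of Aldous and Diaconis in card shuffling \cite{AD}. Their plateau is a feature of an upper bound for a one-particle density. For the linear BGK equation on a fixed torus, the $L^1$ decay is in fact uniform in the initial data \cite{CCEY}. In the analogy with cards, the deck is the whole gas. The questions are therefore whether $d_N$ has a cutoff, and whether the hypocoercive rate of the kinetic equation locates it.

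The link between $N$-particle and kinetic relaxation has been studied mostly without the position variable. Janvresse \cite{Ja} proved Kac's spectral gap conjecture, and Carlen, Carvalho and Loss \cite{CCL} computed the gap. Mischler and Mouhot \cite{MM} obtained relaxation uniformly in $N$, in distances normalized per particle. In total variation, Pillai and Smith \cite{PS} found the order of the mixing time of Kac's walk on the sphere. Recently Jain and Mizgerd \cite{JM} proved cutoff for that walk when a single particle carries all the energy. There the mixing time is set by the largest fragment of that energy. For inhomogeneous gases, the available estimates on correlations \cite{PPS} control marginals on bounded time intervals. Time-uniform estimates of this type are known for Brownian particles \cite{BD}. Marginals do not determine $d_N$, and neither does the decay theory of the kinetic equation itself \cite{DV,GMM,Lee}. To our knowledge, no cutoff has been established for a collisional gas with free transport.

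\begin{theorem}[{\bf distance to equilibrium of the $N$-particle gas}]\label{thm:main}
Let $f^I$ be admissible.
\begin{enumerate}[label=(\alph*)]
\item $H(t)$ decays exponentially, and
\begin{equation}\label{profile}
 \lim_{N\to\infty}\ \sup_{t\ge\log N}\Big|\,d_N(t)-\erf\Big(\tfrac12\sqrt{NH(t)}\Big)\Big|=0\ .
\end{equation}
\item Suppose that $e^tH(t)$ does not tend to $0$. Then there are $\lambda\in(0,\frac12]$ and $q\in\N_0$ with $H(t)\asymp t^{2q}e^{-2\lambda t}$ as $t\to\infty$, and \eqref{profile} holds with the supremum taken over all $t\ge0$. In particular the gas has a cutoff with a bounded window: for every $\eps\in(0,1)$,
\[
 \inf\{t:\ d_N(t)\le\eps\}=\frac{\log N}{2\lambda}+\frac q\lambda\log\log N+O(1)\ .
\]
\end{enumerate}
\end{theorem}

The next result shows that case (b) is the generic one and identifies $\lambda$. Let $\LL$ be the linearization of \eqref{boltz} around $M_1$, acting on $h=f/M_1-1$. Let $\lgap$ be its spectral gap in $L^2(\mu)$. The collision part of $\LL$ annihilates every function of $x$, so this gap is created by the transport term. With $h^I:=f^I/M_1-1$ we set
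\[
 \llin:=\liminf_{t\to\infty}\Big(-\frac1t\log\|e^{t\LL}h^I\|_{L^1(\mu)}\Big)\ .
\]

\begin{theorem}[{\bf location of the cutoff}]\label{thm:rate}
For all $L$ and $\beta$ we have $0<\lgap\le\frac{d-1}{2d}<\frac12$. Let $f^I$ be admissible with $\llin\le\frac12$. Then there is $\lambda\in[\lgap,\llin]$ such that Theorem~\ref{thm:main}(b) applies, with this $\lambda$, to the data $M_1+s(f^I-M_1)$ for all but finitely many $s\in[0,1]$.
\end{theorem}

\begin{remark}
\begin{enumerate}[label=(\alph*)]
\item We have $\llin=\lgap$ unless the component of $h^I$ along the finitely many slowest modes of $\LL$ vanishes. Hence the cutoff occurs at $(1+o(1))\log N/(2\lgap)$ for a dense set of admissible data. For pure density perturbations in a large box, the condition $\llin\le\frac12$ always holds; see Remark~\ref{rem:box}.
\item The error function in \eqref{profile} is the one obtained for $N$ independent samples from $f(t)$. Thus the correlations produced by the collisions do not affect the distance to equilibrium. Profiles of this Gaussian form are known for the exclusion process \cite{La} and for small random perturbations of finite dimensional flows \cite{BJ}. A different cutoff for a Boltzmann-type equation, as the dimension of the one-particle space grows, was found in \cite{CLL}.
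\item If $H(t)=o(e^{-t})$, then \eqref{profile} says that the gas has mixed by time $\log N$. This is the time scale on which the last particle has its first collision. We do not locate the transition in this exceptional case.
\item The range of $\beta$ is fixed as $N\to\infty$, and the collision rate is bounded. We do not treat hard spheres, exact vacuum or deterministic initial configurations, and we obtain no rate of convergence in \eqref{profile}.
\end{enumerate}
\end{remark}

Since \eqref{master} is an $L^1$ contraction, it suffices to construct an approximate solution whose residual is small in total variation up to times of order $\log N$. There are two obstacles. First, expansions in collision clusters converge only for a short time, after which the clusters percolate. We show that almost all clusters can be dissolved into independent particles, so that the expansion can be restarted. Second, we control the velocity tails of $f(t)/M_1$ only in $L^p(\mu)$ with $p$ close to $1$, whereas the cutoff is an $L^2$ effect. We therefore use a hierarchy with two kinds of variables.

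Several ingredients come from earlier work. The algebraic formalism goes back to Doi \cite{Doi}, and coagulation equations for collision clusters appear in \cite{PSW}. Truncating the number of excitations is a device from the theory of Bose gases \cite{LNS}. The two kinds of variables are a many-particle form of the splitting in \cite{GMM}.

The paper proceeds as follows. In \S\ref{sec:kin} we find the asymptotics of \eqref{boltz} and prove Theorem~\ref{thm:rate}. In \S\ref{sec:alg} we introduce the algebra in which the $N$-particle law is expanded. Bounded times are treated in \S\ref{sec:layer}, and times of order $\log N$ in \S\ref{sec:long}. Theorem~\ref{thm:main} is proved in \S\ref{sec:cutoff}. Two lemmas on the kinetic equation are proved in the Appendix.

\section{Decay of the kinetic equation}\label{sec:kin}

From now on densities refer to $\mu^n$. We write $\|\cdot\|_p$ for the norm of $L^p(\mu^n)$ and $\av\cdot$ for the integral. The constant function $1$ on $Z$ is denoted by $\mm$, and $g_t:=f(t)/M_1=\mm+h_t$. Fix $B>\max\beta$ and let $\TT:=-v\cdot\nabla_x$. For a function $u(z,z_*)$ of two particles we put
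\[
 \CC u:=\beta(x-x_*)(\PP u-u)\ ,\qquad \DD u(z):=\int\big[\CC u(z,z_*)+\CC u(z_*,z)\big]\,\mu(\mathrm{d}z_*)\ .
\]
The operator $\PP$ is a conditional expectation for $\mu^2$. Hence $\CC$ and $\DD$ are bounded on every $L^p$, the operator $\CC+B$ preserves positivity, $\CC(\mm\otimes\mm)=0$ and $\av{\CC u}=0$. With $\Gamma(h):=\frac12\DD(h\otimes h)$, equation \eqref{boltz} takes the two forms
\[
 \partial_tg=\TT g+\Gamma(g)\ ,\qquad \partial_th=\LL h+\Gamma(h)\ ,\qquad\text{where }\ \LL h=\TT h+\DD(\mm\otimes h)\ .
\]
Evolution equations are understood in the mild sense. Since $\Gamma$ is a bounded quadratic map on $L^1$ and the mass is conserved, there is a unique global solution $g_t\ge0$.

\begin{lemma}\label{lem:spec}
Let $1<p\le2$ and $0<\ell<1$.
\begin{enumerate}[label=(\alph*)]
\item The spectrum of $\LL$ on $L^p$ in $\{\Re\zeta\ge-\ell\}$ consists of finitely many eigenvalues. Their spectral projection $\Pi_\ell$ has finite rank, does not depend on $p$, and maps into $L^2$. Moreover $\|e^{t\LL}(I-\Pi_\ell)\|_{p\to p}\le Ce^{-\ell't}$ for some $\ell'>\ell$.
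\item $e^{t\LL}$ is a contraction on $L^2$. The only eigenvalue with $\Re\zeta\ge0$ is $0$. Its spectral projection $\Pi_0$ is the orthogonal projection onto $\ker\LL=\spn\{1,v_1,\dots,v_d,|v|^2\}$.
\item $-\frac{d-1}{2d}$ is an eigenvalue.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:conv}
Let $f^I$ be admissible. For all $p>1$ sufficiently close to $1$ we have $h\in C([0,\infty);L^p)$ and $\|\Gamma(h_t)\|_p\le\eps_t\|h_t\|_p$, where $\eps_t\to0$ as $t\to\infty$.
\end{lemma}

Both lemmas are proved in Appendix~\ref{app}. We fix such a $p\in(1,\frac32)$. The conservation laws give $\Pi_0h_t=0$ and $\Pi_0\Gamma(h_t)=0$. By Duhamel's formula, the two lemmas and Gronwall's inequality,
\[
 \lambda_0:=\liminf_{t\to\infty}\Big(-\frac1t\log\|h_t\|_p\Big)>0\ .
\]
We now fix
\begin{equation}\label{lambdas}
 \lambda_*:=\min\{\lambda_0,\tfrac12\}\ ,\qquad \lambda_1\in\big(2\lambda_*/p\,,\,2\lambda_*\big)\ ,\qquad \Pi:=\Pi_{\lambda_1}\ .
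\end{equation}

\begin{proposition}\label{prop:asym}
There is $\phi$ in the range of $\Pi$, with $\Pi_0\phi=0$, such that
\[
 h_t=h^{(1)}_t+h^{(2)}_t\ ,\qquad h_t^{(1)}=e^{t\LL}\phi\ ,\qquad \|h_t^{(2)}\|_p\le Ce^{-\lambda_1t}\ .
\]
If $\lambda_0\le\frac12$, then $2H(t)\sim\|h_t^{(1)}\|_2^2\asymp t^{2q}e^{-2\lambda_0t}$ for some $q\in\N_0$. If $\lambda_0>\frac12$, then $H(t)$ and $\|h^{(1)}_t\|_2^2$ are $o(e^{-t})$.
\end{proposition}

\begin{proof}
We have $\|\Gamma(h_t)\|_p\le C\|h_t\|_p^2\le Ce^{-\lambda't}$ for some $\lambda'>\lambda_1$. Hence
\begin{equation}\label{phi}
 \phi:=\Pi h_0+\int_0^\infty e^{-s\LL}\Pi\,\Gamma(h_s)\dd s
\end{equation}
is well defined. By Duhamel's formula, both $\Pi h_t-e^{t\LL}\phi$ and $(I-\Pi)h_t$ are $O(e^{-\lambda_1t})$ in $L^p$. If $\lambda_0\le\frac12$, then $\lambda_0<\lambda_1$, and the Jordan form of $\LL\Pi$ gives $a(t):=\|h^{(1)}_t\|_2\asymp t^qe^{-\lambda_0t}$. If $\lambda_0>\frac12$, then $\lambda_1>\frac12$ and $a(t)^2=o(e^{-t})$.

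Next, $H(t)=\av{\Phi(h_t)}$ with $\Phi(y)=(1+y)\log(1+y)-y\le C\min\{y^2,|y|^p\}$. Therefore
\[
 \Phi(h_t)\le C\big(|h^{(1)}_t|^2+|h_t^{(2)}|^p\big)\ .
\]
Since $p\lambda_1>2\lambda_*$, this settles the case $\lambda_0>\frac12$. In the other case $\|h^{(2)}_t\|_p^p=o(a^2)$, and $h^{(1)}_t/a$ stays in a compact subset of $L^2$. So $\Phi(h_t)/a^2$ is uniformly integrable as $t\to\infty$, and it differs from $\frac12(h^{(1)}_t/a)^2$ by a term that tends to $0$ in measure. Thus $H/a^2\to\frac12$.
\end{proof}

In particular, case (b) of Theorem~\ref{thm:main} is the case $\lambda_0\le\frac12$, and then $\lambda=\lambda_0$.

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
The bounds on $\lgap$ follow from Lemma~\ref{lem:spec}. Let $h^s_t$ be the solution with datum $sh^I$. For $s\in[0,1]$ it tends to $0$ in $L^p$, for some $p=p(s)>1$. Solutions depend analytically on their data on bounded time intervals, and $0$ is exponentially stable in $\ker\Pi_0$, also for complex data. By compactness of $[0,1]$, there are one $p>1$ and a connected complex neighborhood $\Omega$ of $[0,1]$ on which $h^s_t$ is analytic in $s$ and decays exponentially in $L^p$, uniformly in $s$.

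Let $\lambda$ be the supremum of all $\ell$ with $\sup_{s\in\Omega}\|h^s_t\|_p=O(e^{-\ell t})$. Since $\partial_sh^s_t|_{s=0}=e^{t\LL}h^I$, Cauchy's estimate gives $\lambda\le\llin\le\frac12$. Choose $\ell\in(\lambda,2\lambda)$ such that no eigenvalue has its real part in $[-\ell,-\lambda)$. Formula \eqref{phi}, with $\Pi_\ell$ in place of $\Pi$, defines an analytic function $s\mapsto\phi^s$. As before, $h^s_t=e^{t\LL}\phi^s+O(e^{-\ell t})$, uniformly in $\Omega$. By the definition of $\lambda$, the function $\phi^s$ is not identically zero. So it has finitely many zeros in $[0,1]$. For every other $s\in[0,1]$ the decay rate of $h^s_t$ is exactly $\lambda$, and $-\lambda$ is the real part of an eigenvalue.
\end{proof}

\begin{remark}\label{rem:box}
Let $f^I=\varrho^I(x/L)M_1(v)$ with a fixed non-constant $\varrho^I$, and let $L\to\infty$ while the range of $\beta$ stays bounded. Then $\llin\to0$. Indeed, $h^I$ has a Fourier component $e^{ik\cdot x}$ with $0\ne k\to0$. In the notation of Appendix~\ref{app}, $\LL$ acts on this mode as $\LL_k=-ik\cdot v-1+\KK_k$, and $\KK_k$ converges in norm to the compact operator $\KK_0$. Hence $(\zeta+1+ik\cdot v)^{-1}\KK_k\to(\zeta+1)^{-1}\KK_0$ in norm, and $(\zeta-\LL_k)^{-1}1\to1/\zeta$ uniformly on every sufficiently small circle $|\zeta|=\ell$. So the spectral projection of $1$ for the disc $|\zeta|<\ell$ is eventually non-zero.
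\end{remark}

\section{An algebra of particle configurations}\label{sec:alg}

\subsection{Poisson gases}

Let $\cA$ be the space of sequences $A=(A_n)_{n\ge0}$ of symmetric functions $A_n\in L^1(\mu^n)$ with $\|A\|:=\sum_n\|A_n\|_1<\infty$. A function of $n$ variables is identified with its symmetrization and regarded as an element of degree $n$. With the symmetrized tensor product, $\cA$ is a commutative Banach algebra. Its unit $1$ has degree $0$, while $\mm$ has degree $1$. The functional $\av A:=\sum_n\av{A_n}$ is multiplicative. Elements with finitely many non-zero components are called polynomials. We write $(\cN A)_n:=nA_n$.

A non-negative element of norm one is the law of a random finite configuration, and the product is the law of the union of independent configurations. We set
\[
 \Poi(A):=\exp(A-\av A)\ ,\qquad \RN A:=\sqrt N\,A_N\ ,\qquad \|A\|_*:=\sqrt N\sup_n\|A_n\|_1\ .
\]
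Then $\Poi(A+A')=\Poi(A)\Poi(A')$, $\|\RN A\|_1\le\|A\|_*$ and $\|AA'\|_*\le\|A\|_*\|A'\|$. If $u$ has degree one, then
\begin{equation}\label{poi1}
 \|\Poi(u)\|=e^{\|u\|_1-\av u}\ ,\qquad\text{and}\qquad \|\Poi(Nu)\|_*\le C\av u^{-1/2}\quad\text{if }u\ge0\ .
\end{equation}
By Stirling's formula, $F_N(0)=c_N\RN\Poi(Ng_0)$ with $c_N\to\sqrt{2\pi}$.

If $\nu\ge0$ and $\nu_0=0$, then $\Poi(\nu)$ is the law of the union of the clusters in a Poisson process $\mathcal X$ with intensity $\nu$ on $\bigcup_nZ^n$. Let $\zeta=u\nu$ pointwise, with $u$ symmetric. By Mecke's formula \cite[Ch.~4]{LP}, $\Poi(\nu)(\zeta-\av\zeta)$ is the image under the union map of the law of $\mathcal X$, weighted with the compensated sum $I(u):=\sum_{c\in\mathcal X}u(c)-\av{u\nu}$. In particular
\begin{equation}\label{mecke}
 \|\Poi(\nu)(\zeta-\av\zeta)\|\le\big(\E\,I(u)^2\big)^{1/2}=\av{u^2\nu}^{1/2}\ .
\end{equation}
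The inequality of von Bahr and Esseen \cite{vBE} gives $\E|I(u)|^p\le2\av{|u|^p\nu}$.

The factorial moments of $A$ are $\kappa_m(A):=\sum_n\binom nm\int A_n\dd\mu^{n-m}$. The map $\kappa:=\sum_m\kappa_m$ is the algebra homomorphism with $\kappa(u)=u+\av u$ in degree one. For $y>0$ let
\[
 [A]_y:=\sum_{m\ge0}y^m\|\kappa_m(|A|)\|_p\ .
\]
This norm is submultiplicative, monotone in $|A|$, and at least $\|A\|$. The identity $(1+s)^{n-m}\binom nm=\sum_l\binom{m+l}m\binom n{m+l}s^l$ shows that
\begin{equation}\label{shift}
 [(1+s)^{\cN}A]_y\le[A]_{y+s+ys}\ ,\qquad s\ge0\ .
\end{equation}

Let $W$ be the homomorphism with $Wu=\sqrt N(u-\av u)$ in degree one. On polynomials, $W^{-1}=N^{-\cN/2}\kappa$. We shall apply $W$ to elements of
\[
 Y_{j,k}:=L^p\big(\mu^k;L^2(\mu^j)\big)\ ,
\]
with norm $\|\cdot\|_{j,k}$. We call the $j$ inner variables \emph{regular} and the $k$ outer variables \emph{rough}. Put $\vartheta:=\frac1p-\frac12$.

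\begin{lemma}\label{lem:tv}
There is an absolute constant $C$ such that for $u\in Y_{j,k}$ and $m=j+k$,
\[
 \|\Poi(Ng_t)\,Wu\|_*\le Ce^{CNH(t)}\,6^m\sqrt{m!}\,(N/m)^{\vartheta k}\,\|u\|_{j,k}\ .
\]
The same bound holds with $\mm$ in place of $g_t$ and $0$ in place of $H(t)$.
\end{lemma}

\begin{proof}
Write $\Poi(Ng_t)=\Poi(N\mm/3)\,\Poi(N(\mm/3+h_t))\,\Poi(N\mm/3)$. By \eqref{poi1}, the first factor is bounded in $\|\cdot\|_*$. The second has norm $\exp(2N\av{(h_t+\frac13)_-})\le e^{CNH(t)}$. This proves the case $m=0$.

For $m\ge1$ we write the third factor as $\Poi(\Lambda\mm)^m$ with $\Lambda=N/(3m)$, and assign one copy to each variable of $u$. Let $I_1,\dots,I_m$ be the corresponding independent compensated sums. Mecke's formula gives
\[
 \|\Poi(N\mm/3)\,Wu\|\le(\sqrt N/\Lambda)^m\,\E\big|(I_1\otimes\dots\otimes I_m)u\big|\ .
\]
Apply the von Bahr--Esseen inequality to the rough variables, one at a time. Then apply Jensen's inequality and the $L^2$ isometry to the regular ones. The expectation is at most $(2\Lambda)^{k/p}\Lambda^{j/2}\|u\|_{j,k}$. So the right hand side is at most $2^k(3m)^{m/2}\Lambda^{\vartheta k}\|u\|_{j,k}$. Finally $m^m\le e^mm!$ and $2\sqrt{3e}<6$.
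\end{proof}

\subsection{The generator}

If an operator $O$ acts on functions of one variable, or of two variables, let $\widehat O$ be its sum over all variables, or over all unordered pairs of variables. Then
\[
 \cG:=\widehat\TT+N^{-1}\widehat\CC
\]
preserves the degree. In degree $N$ it is the generator of \eqref{master}, whose semigroup is an $L^1$ contraction. Let $\{A,A'\}$ be the sum of $\CC$, applied to $A\otimes A'$, over all pairs formed by a variable of $A$ and a variable of $A'$. The operators $\widehat\TT$, $\cN$ and $\{A,\cdot\}$ are derivations, and
\begin{equation}\label{leibniz}
 \widehat\CC(AA')=(\widehat\CC A)A'+A\,\widehat\CC A'+\{A,A'\}\ ,\qquad \widehat\CC e^A=\big(\widehat\CC A+\tfrac12\{A,A\}\big)e^A\ .
\end{equation}
Since $\av{\CC u}=0$, every $u$ of degree two satisfies
\begin{equation}\label{kappaC}
 \kappa(\CC u)=\CC u+\DD u\ ,\qquad\text{that is,}\qquad \CC u=N^{-1}W\CC u+N^{-1/2}W\DD u\ .
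\end{equation}

\begin{lemma}\label{lem:conj}
For a time dependent polynomial $U$,
\[
 (\partial_t-\cG)\big(\Poi(Ng_t)\,WU\big)=\Poi(Ng_t)\,W\big(\partial_t-\widehat\LL-\cV_t\big)U\ ,
\]
where the first term of
\begin{equation}\label{V}
 \cV_t:=\tfrac12\CC(g_t\otimes g_t)+\widehat{\DD(h_t\otimes\cdot)}+N^{-1/2}\,\widehat{\CC(g_t\otimes\cdot)}+N^{-1/2}\,\widehat\DD+N^{-1}\widehat\CC
\end{equation}
acts by multiplication.
\end{lemma}

\begin{proof}
By \eqref{leibniz} and the equation for $g_t$, conjugating $\cG-\partial_t$ with $\Poi(Ng_t)$ gives
\[
 \widehat\TT+\tfrac N2(\CC-\DD)(g_t\otimes g_t)+\{g_t,\cdot\}+N^{-1}\widehat\CC-\partial_t\ .
\]
The first and last terms commute with $W$. By \eqref{kappaC}, the second term equals $\frac12W\CC(g_t\otimes g_t)$. For $u,u'$ of degree one, \eqref{kappaC} also gives
\begin{align*}
 \{g_t,Wu\}&=W\big(N^{-1/2}\CC(g_t\otimes u)+\DD(g_t\otimes u)\big)\ ,\\
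 N^{-1}\{Wu,Wu'\}&=W\big(N^{-1}\CC+N^{-1/2}\DD\big)(u\otimes u')\ .
\end{align*}
By the Leibniz rules, this proves the claim for products of elements of degree one. Their span is dense.
\end{proof}

\section{The initial layer}\label{sec:layer}

\begin{definition}
A \emph{cluster measure} is an element $\nu\ge0$ of $\cA$ such that $\nu_0=0$, $\nu_1>0$ a.e., every $\nu_k$ has a lower semicontinuous version, and $[\nu]_y<\infty$ for some $y>0$. A \emph{tilt} of $\nu$ is a sequence $\nu^N$ such that, for some $c$ and all large $N$,
\[
 e^{-ck/\sqrt N}\nu_k\le\nu^N_k\le e^{ck/\sqrt N}\nu_k\qquad\text{for all }k\ .
\]
A sequence $(F_N)$ is \emph{of type $\nu$} if, for every $\eta>0$, there are finitely many tilts $\nu^{N,i}$ and bounded real sequences $c_N^i$ with
\[
 \limsup_{N\to\infty}\Big\|F_N-\sum_ic^i_N\,\RN\Poi(N\nu^{N,i})\Big\|_1\le\eta\ .
\]
\end{definition}

The following proposition says that, at any fixed time, the gas is built from independent clusters of which almost all are single particles. It is essential that the radius $y$ does not depend on $\eps$.

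\begin{proposition}\label{prop:layer}
For every $T>0$ there is $y\in(0,1]$ with the following property. For every $\eps>0$, the sequence $(F_N(T))$ is of type $\nu$ for a cluster measure $\nu$ with $\kappa_1(\nu)=g_T$ and $[\nu-g_T]_y\le\eps$.
\end{proposition}

The sequence $(F_N(0))$ is of type $g_0$. So the proposition follows by applying the next two lemmas alternately, $\lceil T/\tau\rceil$ times.

\subsection{Growth of clusters}

\begin{lemma}\label{lem:grow}
Given $T$, there is $\tau>0$ with the following property. Let $t_0\le T$ and $y\le1$. Let $(F_N(t_0))$ be of type $\nu(0)$, where $\kappa_1(\nu(0))=g_{t_0}$ and $[\nu(0)-g_{t_0}]_y\le y^2/4$. Then, for $0\le t\le\tau$, the sequence $(F_N(t_0+t))$ is of type $\nu(t)$ for a cluster measure with $\kappa_1(\nu(t))=g_{t_0+t}$ and $[\nu(t)]_{y/4}<\infty$.
\end{lemma}

\begin{proof}
\emph{Step 1: the coagulation equation.} We let $\nu(t)$ solve
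\begin{equation}\label{coag}
 \partial_t\nu=\widehat\TT\nu+\tfrac12\{\nu,\nu\}+\tfrac B2(\cN\nu)^2-B\cN\nu\ .
\end{equation}
The two quadratic terms together form the bracket built from the positive operator $\CC+B=\beta\PP+(B-\beta)$. So Duhamel's formula expresses $\nu_k(t)$, recursively in $k$, through positive operations. It follows that the flow preserves order and, by Fatou's lemma, lower semicontinuity. As $B>\max\beta$, it also follows that $\nu_k(t)>0$ a.e.\ for all $k\ge1$ and $t>0$. The flow commutes with $e^{s\cN}$, so it maps tilts of $\nu(0)$ to tilts of $\nu(t)$, with the same constant $c$.

The masses $n_k:=\av{\nu_k}$ satisfy $\dot n_k=\frac B2\sum_{a+b=k}ab\,n_an_b-Bkn_k$. Hence the partial sums $S_l:=\sum_{k\le n}k^ln_k$, $l\ge1$, obey
\[
 \dot S_l\le BS_{l+1}(S_1-1)+\frac B2\sum_{i=1}^{l-1}\binom liS_{i+1}S_{l-i+1}\ .
\]
Initially $S_1\le1$ and $S_2\le1+2\|\kappa_2(\nu(0))\|_p\le\frac32$. Therefore $S_1\le1$ and $\dot S_2\le BS_2^2$. For $l\ge3$ the inequality is linear in $S_l$. So all moments of $(n_k)$ are bounded for $t\le1/(2B)$, and summing the equations shows that $\av{\cN\nu}=1$ persists.

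\emph{Step 2: bounds in $L^p$.} We may now apply $\kappa$ to \eqref{coag}. We use \eqref{kappaC} and
\[
 \kappa_m(\cN\nu)=m\kappa_m(\nu)+(m+1)\int\kappa_{m+1}(\nu)\dd\mu\ .
\]
Up to a term of degree $0$, the last two terms of \eqref{coag} equal $\frac B2(\cN\nu-1)^2$, and $\kappa_0(\cN\nu-1)=0$. Hence $\kappa_1(\nu)$ solves the kinetic equation and equals $g_{t_0+t}$. For $j\ge2$, the function $(\partial_t-\widehat\TT)\kappa_j$ is a sum of bilinear terms in $(\kappa_a,\kappa_b)$, where
\begin{equation}\label{indices}
 1\le a,b\le j\ ,\qquad j\le a+b\le j+2\ .
\end{equation}
Each such term has norm at most $C_Bab$, both in $L^1$ and in $L^p$. This triangular system is locally well posed in both spaces. So $x_j:=\|\kappa_j(\nu(t))\|_p$ satisfies $\dot x_j\le C_B\sum ab\,x_ax_b$ as long as it is finite.

Let $X:=\sup_{t\le T+1}\|g_t\|_p$, $K:=6C_B(X+2)$ and $y_t:=\frac y2e^{-Kt}$. For fixed $n$ put
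\[
 \psi:=\sum_{j=2}^njx_jy_t^{j-2}\ ,\qquad \chi:=\sum_{j=2}^nj(j-2)x_jy_t^{j-2}\ .
\]
Under \eqref{indices} we have $j\le a+b$ and $j-2\ge(a-2)_++(b-2)_+$. Each pair $(a,b)$ occurs for at most three values of $j$. Hence
\[
 \dot\psi\le-K\chi+6C_B(X+2\psi+\chi)(X+\psi)\le K(X+4)\qquad\text{as long as }\psi\le2\ .
\]
By assumption $\psi(0)\le1$. With $\tau:=\min\{1,1/(2B),1/(K(X+4))\}$ we obtain $\psi\le2$ and $y_t\ge y/4$ on $[0,\tau]$, for every $n$. Thus $[\nu(t)]_{y/4}$ is bounded on $[0,\tau]$.

\emph{Step 3: comparison with the master equation.} Let $\nu^N(t)$ be a tilt evolved by \eqref{coag}, and put $G:=\Poi(N\nu^N)$. By Step 2 and \eqref{shift}, the cluster sizes have a uniformly bounded exponential moment. Hence $M:=\av{\cN\nu^N}=1+O(N^{-1/2})$ and $\frac{\mathrm d}{\mathrm dt}\av{\nu^N}=\frac B2M^2-BM$. We use \eqref{leibniz} and the identity
\[
 (\cN-N)^2G=\big(N^2(\cN\nu^N-1)^2+N\cN^2\nu^N\big)G
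\]
to find
\[
 (\partial_t-\cG)G=\frac B{2N}(\cN-N)^2G-\frac{NB}2(M-1)^2G-\zeta^NG\ ,\qquad \zeta^N:=\tfrac B2\cN^2\nu^N+\widehat\CC\nu^N\ .
\]
The first term on the right vanishes in degree $N$. The second is a bounded scalar multiple of $G$. We claim that for $t\in(0,\tau]$, with a bound uniform in $t$ and $N$,
\begin{equation}\label{hide}
 \|(\zeta^N-\av{\zeta^N})G\|_*\to0\ .
\end{equation}

The norm $\|G\|_*$ is bounded by \eqref{poi1}, since $\nu^N\ge\nu_1/2$. Moreover $\zeta^N$ is bounded and converges in $\cA$. Because every $\nu_k(t)$ is positive a.e., the limit can be approximated by polynomials $\zeta$ with $|\zeta|\le C\nu$. Let $\zeta$ be such a polynomial, of degree $k_0$. For large $N$ we can write
\[
 \nu^N=\tfrac13\nu_1+\tfrac13\sum_{k\le k_0}\nu_k+(\text{a non-negative element})\ .
\]
Then \eqref{poi1} and \eqref{mecke} give $\|(\zeta-\av\zeta)G\|_*=O(N^{-1/2})$, which proves \eqref{hide}.

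Thus $\RN G$ solves the master equation up to a bounded scalar multiple of itself and a residual that tends to $0$ in $L^1([0,\tau];L^1)$. By the contraction property, the solution that starts from $\RN G(0)$ equals $c_N(t)\RN G(t)+o(1)$ in $L^1$, with $c_N(t)$ bounded. The lemma follows by linearity.
\end{proof}

\subsection{Dissolving clusters}

\begin{lemma}\label{lem:dissolve}
Let $(F_N)$ be of type $\nu$, with $[\nu]_y<\infty$ and $\kappa_1(\nu)=g$. For every $\eps>0$ it is also of type $\tilde\nu$, for a cluster measure with $\kappa_1(\tilde\nu)=g$ and $[\tilde\nu-g]_y\le\eps$.
\end{lemma}

\begin{proof}
Partition $Z$ into dyadic boxes of generation $n$. Let $Z_1,\dots,Z_J$ be those open boxes in $\{|v|\le n\}$ on which $\inf\nu_1>0$. For $k\le n$, define $\nu^{\rm b}_k$ on each product of $k$ of these boxes as $(1-\frac1n)$ times the infimum of $\nu_k$ on that product. Set $\nu^{\rm b}=0$ elsewhere. By lower semicontinuity, $\nu^{\rm b}\to\nu$ a.e.\ as $n\to\infty$. So $[\nu-\nu^{\rm b}]_y\to0$ by dominated convergence. Hence, for large $n$,
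\[
 \tilde\nu:=\nu-\nu^{\rm b}+\kappa_1(\nu^{\rm b})
\]
satisfies $\kappa_1(\tilde\nu)=g$ and $[\tilde\nu-g]_y\le(2+\frac1y)[\nu-\nu^{\rm b}]_y\le\eps$. It is a cluster measure, as one sees by setting it to zero on the boundaries of the boxes. We fix this $n$.

Let $\nu^N$ be a tilt of $\nu$. Since $\nu-\nu^{\rm b}\ge\nu/n$, the sequence $\nu^N-\nu^{\rm b}$ is a tilt of $\nu-\nu^{\rm b}$. In the factorization
\begin{equation}\label{factor}
 \Poi(N\nu^N)=\Poi\big(N(\nu^N-\nu^{\rm b})\big)\,\Poi(N\nu^{\rm b})
\end{equation}
the first factor therefore has norm one. The second is a power series in the elements $X_\alpha:=1_{Z_\alpha}/\mu(Z_\alpha)$. Write $\kappa_1(\nu^{\rm b})=\sum_\alpha b_\alpha X_\alpha$; all $b_\alpha$ are positive. For $\ell\in\R^J$ the element
\[
 G_\ell:=\Poi\Big(\sum_\alpha(Nb_\alpha+\sqrt N\ell_\alpha)X_\alpha\Big)
\]
is such a series too. For any series $A=\sum_{\mathbf n\in\N_0^J}A(\mathbf n)X^{\mathbf n}$, summation over the lattice hyperplanes $|\mathbf n|=\text{const}$ gives
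\begin{equation}\label{lattice}
 \|A\|_*\le C_J\sup_{\mathbf n}\,(1+|\xi|)^{J+1}N^{J/2}|A(\mathbf n)|\ ,\qquad \xi:=\frac{\mathbf n-Nb}{\sqrt N}\ .
\end{equation}

The coefficients of $\Poi(N\nu^{\rm b})$ form the law of a sum of $N$ i.i.d.\ vectors in $\N_0^J$. These have mean $b$ and finite moments of all orders, and they charge $0$ and all unit vectors. By the local limit theorem with polynomial weights \cite[Thm.~22.1]{BR}, the coefficients multiplied by $N^{J/2}$ converge to a Gaussian density $\varphi(\xi)$, uniformly with the weight $(1+|\xi|)^{J+1}$. In the same sense, the rescaled coefficients of $G_\ell$ converge to $\varphi_b(\xi-\ell)$, where $\varphi_b$ is the centered Gaussian density with covariance $\operatorname{diag}(b)$.

The translates of $\varphi_b$ span a dense subspace of $\{u:(1+|\xi|)^{J+1}u\in C_0(\R^J)\}$. Indeed, a functional that annihilates them is a tempered measure whose convolution with $\varphi_b$ vanishes, and so its Fourier transform is zero. By \eqref{lattice}, we can thus approximate $\Poi(N\nu^{\rm b})$ arbitrarily well, in $\limsup_N\|\cdot\|_*$, by fixed finite linear combinations of the $G_\ell$. We insert these in \eqref{factor}. It remains to note that
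\[
 \nu^N-\nu^{\rm b}+\sum_\alpha\big(b_\alpha+\ell_\alpha/\sqrt N\big)X_\alpha
\]
is a tilt of $\tilde\nu$.
\end{proof}

\section{Evolution up to times of order $\log N$}\label{sec:long}

In this section and the next, $t_N$ is a sequence with
\begin{equation}\label{tN}
 \frac{t_N}{\log N}\to\frac1{2\lambda_*}\ ,\qquad NH(t_N)\to c_*\in[0,\infty)\ .
\end{equation}
We show that, at these times, the remaining correlations involve only the conserved quantities.

\begin{proposition}\label{prop:long}
Let $\eta>0$. Every subsequence has a further subsequence along which
\[
 \limsup_{N\to\infty}\big\|F_N(t_N)-\RN\big(\Poi(Ng_{t_N})\,WV\big)\big\|_1\le\eta
\]
for some polynomial $V$ in the elements of $\ker\LL$ that does not depend on $N$.
\end{proposition}

Fix $\omega:=\lambda_*/p$ and $\gamma\in(\omega,\lambda_*)$. By \eqref{lambdas} and $p>1$,
\begin{equation}\label{exponents}
 2\vartheta\lambda_*<\omega<\gamma<\lambda_*\ ,\qquad 2\omega<\lambda_1\ .
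\end{equation}
Let $a:=\|h^{(1)}_t\|_2$ and $b:=\|h^{(2)}_t\|_p$. By Proposition~\ref{prop:asym}, $a=O(e^{-\gamma t})$, $b=O(e^{-\lambda_1t})$ and $H(t)=o(e^{-2\gamma t})$.

\subsection{A hierarchy with two kinds of variables}

We lift the equation $\partial_tU=(\widehat\LL+\cV_t)U$ to families $\UU=(U_{j,k})$ with $U_{j,k}\in Y_{j,k}$. The polynomial represented by such a family is $\Sigma\UU:=\sum U_{j,k}$. The \emph{level} of $U_{j,k}$ is $m=j+k$.

Let $\BB:=\LL-\Pi$. By Lemma~\ref{lem:spec}, $\|e^{t\BB}\|_{p\to p}\le C_0e^{-\omega t}$ for some $C_0\ge1$. Let $\LL^\sharp$ act as $\LL$ on each regular variable and as $\BB$ on each rough one. A bounded operator on $L^p$ extends with the same norm to Hilbert space valued $L^p$, by the Marcinkiewicz--Zygmund theorem. So the norm
\[
 \tn u:=\sup_{s_1,\dots,s_k\ge0}\big\|\big(e^{s_1(\BB+\omega)}\otimes\dots\otimes e^{s_k(\BB+\omega)}\big)u\big\|_{j,k}\ ,
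\]
in which the semigroups act on the rough variables, satisfies
\begin{equation}\label{renorm}
 \|u\|_{j,k}\le\tn u\le C_0^k\|u\|_{j,k}\ ,\qquad \tn{e^{t\LL^\sharp}u}\le e^{-k\omega t}\tn u\ .
\end{equation}

The remaining part $\VV_t$ of the lifted generator is defined by two rules.
\begin{enumerate}[label=(\roman*)]
\item $\Pi$ acts on each rough variable and makes it regular.
\item In each term of \eqref{V} we insert $g_t=(\mm+h^{(1)}_t)+h^{(2)}_t$ and $h_t=h_t^{(1)}+h_t^{(2)}$, and expand. The variables produced are regular if $h^{(2)}_t$ does not occur and all variables acted on are regular. Otherwise they are rough.
\end{enumerate}
Then $\Sigma(\LL^\sharp+\VV_t)=(\widehat\LL+\cV_t)\Sigma$.

Each elementary operation in $\VV_t$ is bounded uniformly in $j$ and $k$. For (i) this holds because $\Pi$ has finite rank and maps into $L^2$. For (ii), the operators $\CC$ and $\DD$ are bounded on $L^2$ and on $L^p$, and declaring a regular variable rough does not increase $\|\cdot\|_{j,k}$. Each operation produces at most two variables and commutes with the semigroups in the variables it does not touch. So passing to $\tn\cdot$ costs at most a factor $C_0^2$.

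For a function $R(t)$ with values in $[12,24]$ we define
\[
 \|\UU\|_t:=\sum_{j,k}w_{j,k}(t)\,\tn{U_{j,k}}\ ,\qquad w_{j,k}(t):=\sqrt{m!}\;R(t)^me^{k\omega t}\ .
\]

\begin{lemma}\label{lem:V}
There are $C_1,c_1>0$, independent of $N$ and $R$, with the following property. If $\UU$ has a single non-zero component, of level $m\le Ne^{-2\gamma t}$, then
\[
 \|\VV_t\UU\|_t\le(m+1)\,\epsilon(t)\,\|\UU\|_t\ ,\qquad \epsilon(t):=C_1e^{-c_1t}\ .
\]
\end{lemma}

\begin{proof}
For each term we multiply the number of summands, the norm of one summand and the ratio of the weights. Since $\CC(\mm\otimes\mm)=0$, the regular part of $\CC(g_t\otimes g_t)$ is $O(a)$, and its rough part is $O(b)$. Up to constants, the results are as follows.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{l|c|l}
 \text{term}&\text{change of level}&\text{bound}\\\hline
 \widehat\Pi&0&m\,e^{-\omega t}\\
 \CC(g_t\otimes g_t)&+2&(m+1)\,(a+be^{2\omega t})\\
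 \widehat{\DD(h_t\otimes\cdot)}&0&m\,(a+be^{\omega t})\\
 N^{-1/2}\widehat{\CC(g_t\otimes\cdot)}&+1&m\sqrt{m/N}\,(e^{\omega t}+be^{2\omega t})\\
 N^{-1/2}\widehat\DD&-1&m\sqrt{m/N}\\
 N^{-1}\widehat\CC&0&m\,(m/N)\,e^{\omega t}
\end{array}
\]
We have $\sqrt{m/N}\le e^{-\gamma t}$. By \eqref{exponents}, each bound is $m+1$ times an exponentially decaying function of $t$.
\end{proof}

Let $C$ be the constant of Lemma~\ref{lem:tv}. We fix $T$, depending on $f^I$ but not on $N$, such that
\[
 \int_T^\infty\epsilon\le\log2\ ,\qquad CH(t)\le\tfrac12(\log2)\,e^{-2\gamma t}\quad\text{for }t\ge T\ .
\]
We take $R(t):=24\exp(-\int_T^t\epsilon)$. Since $R\ge12$, Lemma~\ref{lem:tv} becomes
\begin{equation}\label{tv2}
 \|\Poi(Ng_t)\,WU_{j,k}\|_*\le Ce^{CNH(t)}\,2^{-m}\big((N/m)^\vartheta e^{-\omega t}\big)^k\,w_{j,k}(t)\tn{U_{j,k}}\ .
\end{equation}

\subsection{Initial data for the hierarchy}

\begin{lemma}\label{lem:init}
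The sequence $(F_N(T))$ is of type $\nu$ for a cluster measure $\nu$ with the following property. For each tilt $\nu^N$ there are families $\UU^N$, of levels at most $Ne^{-2\gamma T}$, such that $\|\UU^N\|_T$ is bounded and
\[
 \|\Poi(N\nu^N)-\Poi(Ng_T)\,W\Sigma\UU^N\|_*\to0\ .
\]
\end{lemma}

\begin{proof}
Let $y$ be given by Proposition~\ref{prop:layer}, and put $R_T:=24C_0e^{\omega T}$. Choose first $\delta>0$ and then $\eps>0$ such that
\[
 \delta\le e^{-2\gamma T}\ ,\qquad 3R_T\sqrt\delta\le y/9\ ,\qquad 4\eps<\delta\log(1+y/9)\ ,\qquad 162\,\eps R_T^2\le y^2\ .
\]
Let $\nu$ correspond to this $\eps$.

For a tilt we have $|\nu^N-\nu|\le((1+s)^\cN-1)\nu$ with $s=O(N^{-1/2})$. By convexity, $(1+s)^k-1\le\frac{3s}y(1+\frac y3)^k$ for $s\le y/3$. So \eqref{shift} gives $[\nu^N-\nu]_{y/3}=O(N^{-1/2})$. For large $N$, the element $A:=\nu^N-g_T$ therefore satisfies
\[
 [A]_{y/3}\le2\eps\ ,\qquad \|\kappa_1(A)\|_p\le c/\sqrt N\ .
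\]

Put $E:=\Poi(NA)$. Then $\Poi(N\nu^N)=\Poi(Ng_T)E$ and $[E]_{y/3}\le e^{4\eps N}$. Let $E'$ be the part of $E$ of degree at most $\delta N$. By \eqref{shift},
\begin{equation}\label{tail}
 [E-E']_{y/9}\le(1+y/9)^{-\delta N}[E]_{y/3}\to0\ .
\end{equation}
We take $\UU^N:=W^{-1}E'$, with all variables rough. The approximation property then follows from \eqref{poi1} and \eqref{tail}.

By \eqref{renorm} and \eqref{tail},
\[
 \|\UU^N\|_T\le\sum_{m\le\delta N}\big(R_T\sqrt{m/N}\big)^m\|\kappa_m(E')\|_p\le o(1)+\sum_{m\le\delta N}\big(R_T\sqrt{m/N}\big)^m\|\kappa_m(E)\|_p\ .
\]
Now $\kappa(E)=\exp\big(N\sum_{j\ge1}\kappa_j(A)\big)$. For $0\le u\le y/3$ this gives
\[
 u^m\|\kappa_m(E)\|_p\le\exp\big(c\sqrt N\,u+18\eps Nu^2/y^2\big)\ .
\]
With $u=3R_T\sqrt{m/N}$, the $m$-th term of the last sum is at most $3^{-m}\exp(3cR_T\sqrt m+m)$. This is summable.
\end{proof}

\subsection{The moving truncation}

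\begin{proof}[Proof of Proposition~\ref{prop:long}]
Take $\nu$ from Lemma~\ref{lem:init}. Approximate $F_N(T)$, up to $\eta/2$, by a finite combination of the $\RN\Poi(N\nu^{N,i})$. The same combination of the families from Lemma~\ref{lem:init} is a family $\UU(T)$ with $\|\UU(T)\|_T\le K$, where $K$ depends on $\eta$ but not on $N$.

Let $Q_t$ delete all components of level greater than $Ne^{-2\gamma t}$. On $[T,t_N]$ we solve the finite linear system
\[
 \partial_t\UU=\LL^\sharp\UU+Q_t\VV_t\UU\ ,
\]
and we delete the top level whenever $Ne^{-2\gamma t}$ crosses an integer. By \eqref{renorm}, the semigroup compensates the growth of $e^{k\omega t}$ in the weights. The decrease of $R$ contributes $-m\epsilon(t)$ on level $m$. So Lemma~\ref{lem:V} gives $\frac{\mathrm d}{\mathrm dt}\|\UU\|_t\le\epsilon(t)\|\UU\|_t$, and
\begin{equation}\label{apriori}
 \|\UU(t)\|_t\le2K\ ,\qquad T\le t\le t_N\ .
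\end{equation}

By Lemma~\ref{lem:conj}, $\Poi(Ng_t)W\Sigma\UU$ solves $\partial_tG=\cG G$ up to two errors. One is the source that comes from $(I-Q_t)\VV_t\UU$, where $\|\VV_t\UU\|_t\le2K(N+1)\epsilon(t)$. The other consists of at most $N$ jumps, from the deleted levels. Both involve only levels $m\ge Ne^{-2\gamma t}$. On these levels, \eqref{exponents} and the choice of $T$ give
\[
 (N/m)^\vartheta e^{-\omega t}\le1\ ,\qquad e^{CNH(t)}\le2^{m/2}\ .
\]
By \eqref{tv2}, the total error in $\|\cdot\|_*$ is at most $CKN\,2^{-Ne^{-2\gamma t_N}/2}$. This tends to $0$, because $Ne^{-2\gamma t_N}=N^{1-\gamma/\lambda_*+o(1)}$. The contraction property yields
\[
 \limsup_{N\to\infty}\big\|F_N(t_N)-\RN\big(\Poi(Ng_{t_N})\,W\Sigma\UU(t_N)\big)\big\|_1\le\eta/2\ .
\]

At time $t_N$, the quantity $NH$ is bounded, and $N^\vartheta e^{-\omega t_N}\to0$ by \eqref{exponents}. By \eqref{tv2} and \eqref{apriori}, all components with $k\ge1$ together contribute $o(1)$. The components $U_{j,0}$ with $j>j_0$ contribute at most $CK2^{-j_0}$, which is less than $\eta/2$ for a large fixed $j_0$.

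Let $j\le j_0$. By Lemma~\ref{lem:V} and \eqref{apriori}, $U_{j,0}$ is bounded in $L^2$, and $\|(\partial_t-\widehat\LL)U_{j,0}\|_2\le C_jK\epsilon(t)$. By Lemma~\ref{lem:spec}, the operator $(e^{t\LL})^{\otimes j}(I-\Pi_0^{\otimes j})$ decays exponentially on $L^2$. Hence $(I-\Pi_0^{\otimes j})U_{j,0}(t_N)\to0$. The range of $\Pi_0^{\otimes j}$ is finite dimensional, so along a subsequence $U_{j,0}(t_N)\to V_j\in(\ker\LL)^{\otimes j}$ in $L^2$. By Lemma~\ref{lem:tv}, the polynomial $V:=\sum_{j\le j_0}V_j$ has the required property.
\end{proof}

\section{Cutoff for the $N$-particle gas}\label{sec:cutoff}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show that \eqref{tN} implies
\begin{equation}\label{limit}
 d_N(t_N)\to\erf\big(\tfrac12\sqrt{c_*}\big)\ .
\end{equation}
It suffices to prove this, up to an error $O(\eta)$, along a suitable subsequence of any given subsequence. Let $V$ be as in Proposition~\ref{prop:long}. By Proposition~\ref{prop:asym} and $p\lambda_1>2\lambda_*$, we may assume that
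\[
 \sqrt N\,h^{(1)}_{t_N}\to\chi\ \text{ in }L^2\ ,\qquad \|\chi\|_2^2=2c_*\ ,\qquad \chi\perp\ker\LL\ ,\qquad N^{1/p}\|h^{(2)}_{t_N}\|_p\to0\ .
\]
We have
\[
 \Poi(Ng_{t_N})=\Poi(N\mm)\,W\exp\big(\sqrt Nh_{t_N}^{(1)}+\sqrt Nh_{t_N}^{(2)}\big)\ .
\]
Expand the exponential and apply Lemma~\ref{lem:tv} term by term. The factorials make the series converge uniformly in $N$, and all terms that contain $h^{(2)}$ tend to zero. Hence
\begin{equation}\label{DN}
 \limsup_{N\to\infty}\|F_N(t_N)-D_N\|_1\le\eta\ ,\qquad D_N:=\RN\big(\Poi(N\mm)\,W(e^\chi V)\big)\ .
\end{equation}

We compute $D_N$ as a random variable under $\mu^N$. For a complex $u\in L^2$ of degree one, let $\Xi_N(u):=N^{-1/2}\sum_i(u(z_i)-\av u)$. Then
\[
 \RN\big(\Poi(N\mm)\,We^u\big)=\frac{N^{N+1/2}e^{-N}}{N!}\;e^{-\sqrt N\av u}\prod_{i=1}^N\Big(1+\frac{u(z_i)}{\sqrt N}\Big)\ .
\]
The $L^2(\mu^N)$ norm of this function is at most $e^{\|u\|_2^2/2}$. We have $\max_i|u(z_i)|/\sqrt N\to0$ in probability. So the law of large numbers shows that the function equals $(2\pi)^{-1/2}\exp(\Xi_N(u)-\frac12\av{u^2})+o(1)$ in probability.

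We use this for $u=\chi+s\psi$ with $\psi\in\ker\LL$; the convergence is uniform in $|s|\le1$. Note that $\av{\chi\psi}=0$. By polarization, $V$ is a linear combination of powers $\psi^j$, and these are obtained by Cauchy's formula in $s$. It follows that $D_N$ is bounded in $L^2$ and that, in probability,
\[
 D_N=e^{\Xi_N(\chi)-c_*}\,\Theta(\xi_N)+o(1)\ ,\qquad \xi_N:=N^{-1/2}\sum_i\big(v_i,|v_i|^2-d\big)\ ,
\]
with a polynomial $\Theta$ on $\R^{d+1}$. By the central limit theorem, $(D_N,\xi_N)$ converges in law to $(Y\Theta(\xi),\xi)$. Here $\xi$ is Gaussian, and $\log Y$ is normal with mean $-c_*$ and variance $2c_*$. The two are independent, because $\chi\perp\ker\LL$.

It remains to identify $\Theta$. Let $p_N$ and $q_N$ be the densities of $\xi_N$ under $F_N(0)\mu^N$ and under $\mu^N$. Then $F_N^{\rm eq}=(p_N/q_N)(\xi_N)$. The sum of two independent copies of $(v,|v|^2)$ has a density. So Prokhorov's local limit theorem \cite{Pr} gives $p_N\to p_\infty$ and $q_N\to q_\infty$ in $L^1$, with Gaussian limits. Since the moments of $q_N$ are bounded, also $\Theta q_N\to\Theta q_\infty$ in $L^1$.

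The conservation laws imply that $\xi_N$ has the density $p_N$ under $F_N(t_N)\mu^N$ as well. Test \eqref{DN} with bounded continuous functions of $\xi_N$ and use $\E Y=1$. This gives $\|p_\infty-\Theta q_\infty\|_{L^1}\le\eta$. Consequently
\[
 \limsup_{N\to\infty}\|F_N^{\rm eq}-\Theta(\xi_N)\|_1\le\eta\ ,\qquad \big|\,\E|\Theta(\xi)|-1\big|\le\eta\ .
\]
By uniform integrability and independence,
\[
 \|D_N-\Theta(\xi_N)\|_1\to\E|\Theta(\xi)|\;\E|Y-1|\ ,\qquad \E|Y-1|=2\erf\big(\tfrac12\sqrt{c_*}\big)\ .
\]
Together with \eqref{DN}, this proves \eqref{limit}.

Now let $\lambda_0\le\frac12$. The function $H$ is continuous and non-increasing, and $H(t)\asymp t^{2q}e^{-2\lambda_0t}$. For each $c_*>0$ and all large $N$ we can choose $t_N$ with $NH(t_N)=c_*$. Then
\[
 t_N=\frac{\log N}{2\lambda_0}+\frac q{\lambda_0}\log\log N+O(1)\ ,
\]
so \eqref{limit} applies. Both $d_N(t)$ and $\erf(\frac12\sqrt{NH(t)})$ are non-increasing in $t$, with values in $[0,1]$. Using \eqref{limit} for a finite grid of values $c_*$, we see that their difference tends to $0$ uniformly in $t\ge0$. This proves (b), and also (a) in this case.

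If $\lambda_0>\frac12$, then \eqref{tN} holds with $t_N=\log N$ and $c_*=0$. So both functions tend to $0$ at time $\log N$, and (a) follows by monotonicity. The exponential decay of $H$ is part of Proposition~\ref{prop:asym}.
\end{proof}

\appendix
\section{Appendix: Deferred proofs}\label{app}

We write $S_t:=e^{t\TT}$ and $a_k:=\int\big(\frac{1+\sigma_1}2\big)^k\dd\sigma$. The numbers $a_k$ decrease to $0$, and $1-2a_2=\frac{d-1}{2d}$.

\begin{proof}[Proof of Lemma~\ref{lem:spec}]
We have $\LL=\TT-1+\KK$, where $\KK$ is bounded on every $L^p$. On the Fourier mode $e^{ik\cdot x}$ it acts as
\[
 \KK_k=(1+\hat\beta(k))\,\KK'-\hat\beta(k)\,\KK''\ ,\qquad \KK'h(v):=\int h(v')M_1(v_*)\dd\sigma\dd v_*\ ,\qquad \KK''h:=\int hM_1\dd v\ .
\]
The operator $\KK'$ is self-adjoint and compact on $L^2(M_1)$. Indeed, as is classical for Maxwellian molecules, it preserves the Hermite polynomials of each degree $n$. On their leading parts it acts by $P(\xi)\mapsto\int P(\frac{\xi+|\xi|\sigma}2)\dd\sigma$, so its eigenvalues there have modulus at most $a_{n/2}$. The radial eigenfunction of degree four has the eigenvalue $a_2$. Since $\hat\beta(0)=1$, this proves (c).

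By compactness and the Riemann--Lebesgue lemma, $\|\KK_ke^{-isk\cdot v}\KK_k\|\to0$ as $|k|\to\infty$, locally uniformly in $s>0$. So $\KK S_s\KK$ is compact on $L^2$ and norm continuous in $s>0$. As in \cite{Vi}, all terms of order at least two in the Dyson series of $e^{t\LL}$ around $e^{-t}S_t$ are then compact on $L^2$. They are bounded on $L^1$, and hence compact on $L^p$ by Krasnoselskii's interpolation theorem. The essential norm of $e^{t\LL}$ on $L^p$ is therefore at most $C(1+t)e^{-t}$.

The spectral and decay statements in (a) now follow from the structure theorem for quasi-compact semigroups \cite[Thms.~V.3.1, V.3.7]{EN}. The resolvents on $L^2$ and on $L^p$ are meromorphic in $\Re\zeta>-1$, and they agree on $L^2$. So the spectral projections agree on $L^2$. As they have finite rank and $L^2$ is dense, they have the same range.

For (b), note that on $L^2$
\[
 \Re\av{\bar h\,\LL h}=-\tfrac12\big\|\sqrt\beta\,(I-\PP)(h\otimes\mm+\mm\otimes h)\big\|_2^2\le0\ .
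\]
If $\LL h=i\theta h$ with $\theta\in\R$, then the right hand side vanishes, and so $\TT h=i\theta h$. Taking Fourier series, we see that $h\ne0$ is independent of $x$ and that $\theta=0$. Thus $h$ is a collision invariant. Since the semigroup is a contraction, the eigenvalue $0$ is semisimple and its projection is orthogonal.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:conv}]
\emph{Step 1: an $L^p$ estimate.} Let $Q^+(\phi,\psi)(v):=\int\phi(v')\psi(v_*')\dd\sigma\dd v_*$. For fixed $v_*$ and $\sigma$, the map $v\mapsto v'$ is a.e.\ injective. Its Jacobian is $2^{-d}(1+\sigma\cdot e)$, where $e=(v-v_*)/|v-v_*|$. For $p<\frac32$ we have $\int(1+\sigma_1)^{1-p}\dd\sigma<\infty$. So duality and H\"older's inequality give the Young type estimate $\|Q^+(\phi,\psi)\|_{L^p}\le C\|\phi\|_{L^p}\|\psi\|_{L^1}$ for Lebesgue measure; cf.\ \cite{Gu}. Since $|v|^2\le|v'|^2+|v_*'|^2$, a Gaussian weight may be inserted in all three norms. With $p'=p/(p-1)$ this yields
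\begin{equation}\label{young}
 \|\Gamma(u)\|_p\le C\,\|u\|_p\,\big\|e^{|v|^2/(2p')}u\big\|_1\ .
\end{equation}

The moment $J(t):=\av{e^{\alpha|v|^2}g_t}$ satisfies $\dot J\le BJ(J-1)$, and $J(0)\to1$ as $\alpha\to0$. So on each bounded time interval some Gaussian moment is bounded. By \eqref{young}, $g_t$ is then bounded in some $L^p$ on that interval. This and the positivity of $g_t$ justify the $H$-theorem. With $G:=g_t\otimes g_t$ it reads
\[
 -\dot H=\tfrac12\big\langle\beta\,(\PP G-G)\log(\PP G/G)\big\rangle\ge\frac1{2B}\|\CC G\|_1^2\ .
\]
Hence, for each $s_0>0$ and as $t\to\infty$,
\begin{equation}\label{free}
 \int_t^{t+s_0}\|\CC(g_s\otimes g_s)\|_1\dd s\to0\ ,\qquad \|g_{t+s_0}-S_{s_0}g_t\|_1\to0\ .
\end{equation}

\emph{Step 2: weak limits.} We argue by compactness, as in \cite{De}. Let $t_n\to\infty$. By the entropy bound and \eqref{free}, we may pass to a subsequence such that $f(t_n)\rightharpoonup\bar f$ weakly in $L^1$ and
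\begin{equation}\label{aes}
 \|\CC(g_{t_n+s}\otimes g_{t_n+s})\|_1\to0\qquad\text{for a.e.\ }s>0\ .
\end{equation}
Then $f(t_n+s)\rightharpoonup\bar f_s:=S_s\bar f$, and the tensor squares converge weakly too.

Cover $\Td$ by finitely many open cubes $U$ such that $\beta(x-x_*)\ge\beta(0)/2$ on $U\times U$. For a.e.\ $s$ we have $\bar f_s\otimes\bar f_s=\PP(\bar f_s\otimes\bar f_s)$ on each $U\times U$. In particular
\[
 \bar f_s(x,v)\,\bar f_s(x_*,v_*)=\bar f_s(x,v_*)\,\bar f_s(x_*,v)\qquad\text{for a.e.\ }x,x_*\in U\ .
\]
So $\bar f_s$ is a product function on each cube. As $s\to\infty$, its spatial density $\bar\varrho_s$ tends weakly to $1$. For large $s$ it therefore charges every non-empty intersection of two cubes. By connectedness, $\bar f_s=\bar\varrho_s(x)\phi(v)$ on all of $Z$, where $\phi=\int\bar f\dd\tilde x$.

The Fourier coefficient of $\bar f_s$ at $k\ne0$ depends on $s$ through the factor $e^{-isk\cdot v}$. Unless it vanishes, it cannot be a multiple of $\phi$ for two different values of $s$. Hence $\bar f=\phi(v)$ and $\PP(\phi\otimes\phi)=\phi\otimes\phi$, so that $\phi$ is a Maxwellian \cite{CIP}. As the sequence $t_n$ was arbitrary, the spatial density $\varrho(t)$ of $f(t)$ tends weakly to $1$. Thus $\beta*\varrho(t)\ge\frac12$ for all $t\ge t_0$, if $t_0$ is large.

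\emph{Step 3: uniform Gaussian moments.} We follow Bobylev \cite{Bo}. Let $E:=|v|^2+|v_*|^2$. Then $|v'|^2=\frac E2(1+r\,\sigma\cdot e)$ for some $r\in[0,1]$ and some unit vector $e$, so $\int|v'|^{2k}\dd\sigma\le a_kE^k$. Also $1-2a_k\ge\frac14$ for $k\ge2$. For $t\ge t_0$ and $k\ge2$, the moments $m_k:=\av{|v|^{2k}g_t}/k!$ therefore satisfy
\[
 \dot m_k\le-\tfrac18m_k+Ba_k\sum_{j=1}^{k-1}m_jm_{k-j}\ .
\]
By induction, each $m_k$ is bounded in time. Choose $k_0$ with $128Ba_{k_0}\le1$. By Step 1 we can choose $A$ such that $m_k\le A^k/k^2$ for all $k\ge1$ at time $t_0$, and for $k\le k_0$ at all times $t\ge t_0$. Since $\sum_jj^{-2}(k-j)^{-2}\le16k^{-2}$, this bound propagates to all $k$ by induction. So $\sup_{t\ge0}\av{e^{\alpha_\infty|v|^2}g_t}<\infty$ for some $\alpha_\infty>0$. In particular no energy is lost in Step 2, and $f(t)\rightharpoonup M_1$.

\emph{Step 4: strong convergence.} Let $t_n$ and $s$ be as in \eqref{aes}. For one of the cubes $U$, put $\phi_n:=\int_Uf(t_n+s)\dd\tilde x$. Integrating \eqref{aes} gives, in $L^1$,
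\[
 Q^+(\phi_n,\phi_n)-\|\phi_n\|_{L^1}\phi_n\to0\ ,\qquad \|\phi_n\|_{L^1}f(t_n+s)-\varrho(t_n+s)\,\phi_n\to0\quad\text{on }U\times\R^d\ .
\]
The weakly convergent sequence $\phi_n$ can be approximated in $L^1$, uniformly in $n$, by uniformly bounded functions with a fixed compact support. On such functions $Q^+$ is bounded in $H^{(d-1)/2}$ \cite{Li,BoDe}. So $Q^+(\phi_n,\phi_n)$ is relatively compact in $L^1$, and $\phi_n$ converges strongly to a multiple of $M_1$. Hence $f(t_n+s)-\varrho(t_n+s)M_1\to0$ in $L^1(Z)$.

Use this for two values $s<s'$, together with \eqref{free}. Up to $o(1)$ in $L^1$, the density $\varrho(t_n+s')$ is the convolution of $\varrho(t_n+s)$ with the periodized Gaussian $\gamma_{s'-s}$ of variance $(s'-s)^2$. Since $S_{s'}$ is an isometry that fixes $M_1$,
\[
 \limsup_{n\to\infty}\|h_{t_n}\|_1=\limsup_{n\to\infty}\|h_{t_n+s'}\|_1\le\|\gamma_{s'-s}-1\|_{L^1(\mathrm d\tilde x)}\ .
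\]
Letting $s'\to\infty$, we obtain $\|h_t\|_1\to0$.

Finally take $p\in(1,\frac32)$ with $g_0\in L^p$ and $1/(2p')<\alpha_\infty$. By \eqref{young}, Step 3 and Gronwall's inequality, the solution stays in $L^p$ for all times. Interpolating between Steps 3 and 4 gives $\|e^{|v|^2/(2p')}h_t\|_1\to0$. The lemma now follows from \eqref{young}.
\end{proof}

\end{document}
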